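\documentclass[10pt,a4paper,oneside]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{hypothesis}{Hypothesis $\mathrm H(\sigma)$}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Id}{\mathbf{1}}
\newcommand{\JJ}{\mathbf{J}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Obs}{Obs}
\renewcommand{\Im}{\operatorname{Im}}
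\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{On Serre's problem on optimal curves of genus three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Optimal curve, Jacobian, abelian threefold, Serre's obstruction, modular form, $L$-function}
\subjclass[2020]{Primary 11G20; Secondary 11G40, 14K25, 14H45}

\begin{abstract}
We determine the maximal number of points of a genus $3$ curve over $\FF_p$ for almost all primes $p$, assuming the Hasse--Weil conjecture and a weak form of the generalized Riemann hypothesis. This number is $p+1+3\lfloor 2\sqrt p\rfloor$. More precisely, for these primes the cube of every elliptic curve over $\FF_p$ is isogenous to the Jacobian of a plane quartic. The proof rests on an unconditional theorem on the independence of Serre's obstructions for the quotients of the cube of an elliptic curve.
\end{abstract}

\maketitle
\tableofcontents

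\section{Introduction}

\subsection{Optimal curves}

Let $N_q(g)$ be the maximal number of rational points of a (smooth, projective, geometrically connected) curve of genus $g$ over $\FF_q$, and put $m=\lfloor 2\sqrt q\rfloor$. The Hasse--Weil--Serre bound reads
$$N_q(g)\le q+1+gm,$$
and a curve which attains it is called \emph{optimal}. The values of $N_q(1)$ and $N_q(2)$ are known for all $q$, by work of Deuring, Waterhouse and Serre. In the early 1980s Serre raised the problem of finding $N_q(3)$; see \cite{serre} and the survey \cite{survey}.

Take $q=p$ prime. A curve of genus $3$ is optimal exactly when its Jacobian is isogenous to $E^3$, where $E$ is an elliptic curve of trace $-m$. Finding one involves two questions:
\begin{enumerate}
\item Does the isogeny class of $E^3$ contain a threefold with a geometrically indecomposable principal polarization?
\item Is one of these polarized threefolds a Jacobian over $\FF_p$?
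\end{enumerate}
The theory of hermitian modules answers the first one: for $p\ge5$, the answer is yes unless $m^2-4p\in\{-3,-4,-8,-11\}$ \cite{lauter,survey}. But such a threefold may be only the quadratic twist of a Jacobian, and then the curve has $p+1-3m$ points. For this reason Lauter and Serre \cite{lauter} obtain a curve which is close either to the upper bound or to the lower bound, without being able to say which.

\subsection{Serre's obstruction}

Serre proposed to detect the twist with the product of the $36$ even Thetanullwerte. This was carried out by Lachaud and Ritzenthaler \cite{LR} for Ciani quartics, building on \cite{HLP}, and by Lachaud, Ritzenthaler and Zykin \cite{LRZ} in general, building on \cite{igusa,ichikawa}. We use the statement given in \cite{survey}.

\begin{theorem}[\cite{LRZ}]\label{LRZ}
There is a Siegel modular form $\chi_{18}$ of degree $3$ and weight $18$, defined over $\ZZ$, with the following property. Let $A$ be a geometrically indecomposable principally polarized abelian threefold over a field $K$ of characteristic $\ne2$, and let $\eta$ be a nonzero regular $3$-form on $A$. Then $A$ is the Jacobian of a smooth plane quartic over $K$ if and only if $\chi_{18}(A,\eta)$ is a nonzero square in $K$. \qed
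\end{theorem}

This decides the question for a given threefold, and Ritzenthaler \cite{explicit} applied it when $4p-m^2$ is small. Optimal curves of genus $3$ are also known over certain fields of square order \cite{ibukiyama}, and over certain fields of characteristic $2$, $3$ and $7$ \cite{NR,mestre}. For a typical prime, however, $4p-m^2$ is of size $\sqrt p$. The isogeny class then contains very many polarized threefolds, and one has to rule out that $\chi_{18}$ is a non-square on all of them.

\subsection{Statement of the results}

Our answer to Serre's problem is \emph{conditional}. Let $1\le\sigma<5/4$.

\begin{hypothesis}
\leavevmode
\begin{enumerate}
\item For every curve $V$ over $\QQ$, of genus $g$ and conductor $\mathfrak f$, the function
$$\Lambda(V,s)=\mathfrak f^{s/2}\bigl((2\pi)^{-s}\Gamma(s)\bigr)^gL(V,s)$$
is entire of order at most $1$, satisfies $\Lambda(V,s)=\pm\Lambda(V,2-s)$, and has no zero with $\Re s>\sigma$.
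\item The $L$-functions of quadratic Dirichlet characters have no zero with $\Re s>3/4$.
\end{enumerate}
\end{hypothesis}

The Hasse--Weil conjecture and the generalized Riemann hypothesis give $\mathrm H(1)$. Say that an elliptic curve $E/\FF_p$ is \emph{obstructed} if $E^3$ is not isogenous over $\FF_p$ to the Jacobian of a smooth plane quartic.

\begin{theorem}\label{main}
Assume $\mathrm H(\sigma)$ for some $\sigma<5/4$, and let $\eps>0$. The number of primes $p\le X$ for which there is an obstructed elliptic curve over $\FF_p$ is
$$O_\eps\bigl(X^{(4\sigma+1)/6+\eps}\bigr).$$
\end{theorem}

The exponent $(4\sigma+1)/6$ is less than $1$, and it equals $5/6$ when $\sigma=1$. Every integer $t$ with $|t|\le m$ is the trace of an elliptic curve over $\FF_p$. Hence:

\begin{corollary}\label{optimal}
Assume $\mathrm H(\sigma)$ for some $\sigma<5/4$. For all primes $p$ outside a set of density zero,
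$$N_p(3)=p+1+3\lfloor2\sqrt p\rfloor .$$
For the same primes and every integer $t$ with $|t|\le 2\sqrt p$, some smooth plane quartic over $\FF_p$ has Weil polynomial $(T^2-tT+p)^3$. In particular the lower bound $p+1-3\lfloor2\sqrt p\rfloor$ is attained as well. \qed
\end{corollary}

An exceptional set is unavoidable, because of the four discriminants above.

Here is the idea of the proof. To a cyclic subgroup of $E$ of order $N\equiv1\pmod3$ we attach a principally polarized quotient of $E^3$. Its obstruction defines a double cover of the modular curve $X_0(N)$. If $n$ is a product of $r$ suitable primes, the divisors of $n$ give $2^r-1$ obstructions on the single curve $X_0(n)$, and we prove unconditionally that they are independent (Th.~\ref{independence}). An obstructed curve must therefore satisfy about $\log p$ independent quadratic conditions on a curve of genus $p^{o(1)}$.

By the usual argument with Weil's bound, at most $p^{1/2+o(1)}$ points satisfy these conditions. This is too weak, since an isogeny class of trace $-m$ has at most $p^{1/4+o(1)}$ members. The same barrier occurs for cliques in Paley graphs, where Cochrane \cite{cochrane} has recently reached the exponent $2/5$, still above $1/4$. But our covers are defined over $\QQ$ and have small conductors, so we can sum their traces of Frobenius over $p$, in the spirit of Nagao's sums \cite{RS}. This is where the hypothesis is needed. We do not know how to remove it.

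The paper is organized as follows. In Sec.~\ref{quotients} we construct the threefolds. In Sec.~\ref{complex} we study their obstructions over $\CC$ and prove their independence. In Sec.~\ref{variation} we let $p$ vary and prove Th.~\ref{main}. The appendix contains the two standard estimates in which the hypothesis is used.

\section{Quotients of the cube of an elliptic curve}\label{quotients}

\subsection{Definition of the threefolds}\label{definition}

Let $\JJ$ be the $3\times3$ matrix with all entries equal to $1$. For a positive integer $N\equiv1\pmod 3$, the integral symmetric matrix
$$Q_N=\Id+\frac{N-1}{3}\,\JJ$$
has eigenvalues $1,1,N$.

Let $E$ be an elliptic curve over a scheme on which $6N$ is invertible. Composing $Q_N$ with the product polarization, we get a polarization of $E^3$. Its kernel is $E[N]$, embedded diagonally. Let $C\subset E[N]$ be a cyclic subgroup of order $N$. Being cyclic, its diagonal image is isotropic for the alternating pairing on this kernel. So the polarization descends to a principal polarization on
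$$A(E,C)=E^3/\{(x,x,x)\mid x\in C\},$$
see \cite[Prop.~16.8]{milne}. The group $S_3$ acts on this polarized threefold. Curves of genus $3$ with such an action were used by Mestre \cite{mestre} to find optimal curves.

The quotient map is \'etale. Hence a generator $\omega$ of the invariant differentials of $E$ determines a $3$-form $\eta$ on $A(E,C)$ whose pull-back is $\mathrm{pr}_1^*\omega\wedge\mathrm{pr}_2^*\omega\wedge\mathrm{pr}_3^*\omega$. We define
$$f_N(E,C,\omega)=\chi_{18}(A(E,C),\eta).$$
This commutes with base change. Since $\chi_{18}(A,c\eta)=c^{-18}\chi_{18}(A,\eta)$, we have
\begin{equation}\label{weight}
f_N(E,C,c\,\omega)=c^{-54}f_N(E,C,\omega).
\end{equation}

\subsection{Relation with Serre's obstruction}

\begin{lemma}\label{nonsquare}
Let $p\nmid 6N$, and let $(E,C,\omega)$ be defined over $\FF_p$. If $E$ is obstructed, then $f_N(E,C,\omega)$ is zero or a non-square.
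\end{lemma}

\begin{proof}
The form $\chi_{18}$ vanishes on geometrically decomposable threefolds. In characteristic $0$ this is in \cite{igusa}, and it follows in characteristic $p$ by lifting the factors. So if $f_N(E,C,\omega)$ is a nonzero square, Th.~\ref{LRZ} applies and shows that $A(E,C)$ is the Jacobian of a plane quartic. This threefold is isogenous to $E^3$.
\end{proof}

\section{Complex uniformization}\label{complex}

Nothing in this section depends on the hypothesis.

\subsection{A surface in the Siegel half-space}

For $Z\in\HH_3$, write $\chi(Z)$ for the value of $\chi_{18}$ on $\CC^3/(\ZZ^3+Z\ZZ^3)$ with the form $(2\pi i)^3dz_1\wedge dz_2\wedge dz_3$. By \cite{igusa,ichikawa,LRZ},
$$\chi(Z)=\pm2^{-28}\prod_{[\alpha,\beta]\text{ even}}\vartheta[\alpha,\beta](Z),\qquad
\vartheta[\alpha,\beta](Z)=\sum_{x\in\ZZ^3+\alpha/2}e^{\pi i({}^t\!xZx+{}^t\!x\beta)},$$
where $\alpha,\beta\in\{0,1\}^3$. This is a cusp form of weight $18$ for $\Sp_6(\ZZ)$ with integral Fourier coefficients. The sign will play no role.

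Let $e=\JJ/3$, a symmetric idempotent of rank $1$. For $\tau_1,\tau_2$ in the upper half-plane $\HH$, put
$$Z(\tau_1,\tau_2)=\tau_1(\Id-e)+\tau_2e,\qquad \Phi(\tau_1,\tau_2)=\chi(Z(\tau_1,\tau_2)).$$
As $\chi$ is a cusp form, $(\det\Im Z)^9|\chi(Z)|$ is bounded, and so
\begin{equation}\label{bounded}
(\Im\tau_1)^{18}(\Im\tau_2)^9\,|\Phi(\tau_1,\tau_2)|\ll1.
\end{equation}
If $M$ is a $2\times2$ matrix with bottom row $(c,d)$, we write $\mathrm j(M,\tau)=c\tau+d$.

\begin{lemma}\label{modular}
If $\gamma_1,\gamma_2\in\SL_2(\ZZ)$ are congruent modulo $3$, then
$$\Phi(\gamma_1\tau_1,\gamma_2\tau_2)=\mathrm j(\gamma_1,\tau_1)^{36}\,\mathrm j(\gamma_2,\tau_2)^{18}\,\Phi(\tau_1,\tau_2).$$
\end{lemma}

\begin{proof}
The matrix $\gamma_1\otimes(\Id-e)+\gamma_2\otimes e$ is symplectic, and the congruence makes it integral. It sends $Z(\tau_1,\tau_2)$ to $Z(\gamma_1\tau_1,\gamma_2\tau_2)$, with factor of automorphy $\mathrm j(\gamma_1,\tau_1)^2\,\mathrm j(\gamma_2,\tau_2)$.
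\end{proof}

\subsection{Theta functions along the diagonal}

\begin{lemma}\label{nine}
We have $\Phi(\tau_1,\tau_2)=(\tau_2-\tau_1)^9\Psi(\tau_1,\tau_2)$, where $\Psi$ is holomorphic and $\Psi(\tau,\tau)\ne0$ for every $\tau\in\HH$.
\end{lemma}

\begin{proof}
Write $Z(\tau_1,\tau_2)=\tau\Id+u\JJ$, with $\tau=\tau_1$ and $u=(\tau_2-\tau_1)/3$. Then
$$\vartheta[\alpha,\beta](Z)=\sum_x e^{\pi iu(x_1+x_2+x_3)^2}\prod_{k=1}^3e^{\pi i(\tau x_k^2+x_k\beta_k)}.$$
Among the $36$ even characteristics, $27$ have three even components $[\alpha_k,\beta_k]$. At $u=0$ they give products of three even Thetanullwerte of genus one, which do not vanish.

The other $9$ have exactly two odd components, say the first two, and they vanish at $u=0$. Differentiate at $u=0$ and expand $(x_1+x_2+x_3)^2$. A monomial which is even in $x_1$ or in $x_2$ contributes zero, so only $2x_1x_2$ remains. The derivative is thus a nonzero constant times
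$$\vartheta'[1,1](\tau)^2\,\vartheta[\alpha_3,\beta_3](\tau),$$
where $\vartheta'[1,1]$ is the derivative at the origin of the odd theta function of genus one. By Jacobi's derivative formula this product never vanishes.
\end{proof}

\subsection{The modular forms $F_N$}

We call an integer $n$ \emph{admissible} if it is a product of $r\ge1$ distinct primes $\ell$, all satisfying
$$\ell\equiv1\pmod3,\qquad \ell>108\cdot2^r .$$
Until the end of \S\,\ref{covers}, $n$ is admissible and $N$ denotes a divisor of $n$ different from $1$. Let $\psi(N)=\prod_{\ell\mid N}(\ell+1)$, and
$$F_N(\tau)=\Phi(\tau,N\tau)=\chi(\tau Q_N).$$

Suppose that $\diag(N,1)\,\delta=\gamma M$, with $\gamma,\delta\in\SL_2(\ZZ)$ and $M\equiv\Id\pmod3$. Then $\gamma\equiv\delta\pmod 3$ and $\mathrm j(\gamma,M\tau)\,\mathrm j(M,\tau)=\mathrm j(\delta,\tau)$. So Lem.~\ref{modular} gives
\begin{equation}\label{slash}
(F_N|\delta)(\tau):=\mathrm j(\delta,\tau)^{-54}F_N(\delta\tau)=\mathrm j(M,\tau)^{-18}\,\Phi(\tau,M\tau).
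\end{equation}
For $\delta\in\Gamma_0(N)$ we can take $M=\diag(N,1)$. Hence $F_N$ is modular of weight $54$ for $\Gamma_0(N)$.

Let $E_\tau=\CC/(\ZZ+\tau\ZZ)$. The cosets $\Gamma_0(N)\delta$ correspond bijectively to the cyclic subgroups $C_\delta$ of order $N$ of $E_\tau$, in such a way that $(E_\tau,C_\delta)\simeq(E_{\delta\tau},\langle1/N\rangle)$. In particular $E_\tau/C_\delta\simeq E_{N\delta\tau}$.

\begin{lemma}\label{comparison}
We have $f_N(E_\tau,C_\delta,2\pi i\,dz)=N^{18}(F_N|\delta)(\tau)$.
\end{lemma}

\begin{proof}
By \eqref{weight} it is enough to treat $\delta=\Id$. The lattice of $A(E_\tau,\langle1/N\rangle)$ is
$$\ZZ^3+\tfrac1N\ZZ(1,1,1)+\tau\ZZ^3=Q_N^{-1}\ZZ^3+\tau\ZZ^3,$$
and the hermitian form of its polarization has matrix $Q_N/\Im\tau$. In the coordinate $z'=Q_Nz$, these become $\ZZ^3+\tau Q_N\ZZ^3$ and $(\Im\tau Q_N)^{-1}$. Finally $dz_1\wedge dz_2\wedge dz_3=N^{-1}dz'_1\wedge dz'_2\wedge dz'_3$.
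\end{proof}

The next two lemmas say that $F_N$ has a zero of odd order, and that it has few zeros on any orbit of $\SL_2(\ZZ)$.

\begin{lemma}\label{oddzero}
The form $F_N$ has a zero of order $9$ in $\HH$.
\end{lemma}

\begin{proof}
Write $N=a+9b$ with $a\in\{1,4,7\}$, and let
$$M=\begin{bmatrix}a&-3b\\3&1\end{bmatrix}.$$
This matrix is primitive, has determinant $N$, and is congruent to $\Id$ modulo $3$. By the theory of elementary divisors, \eqref{slash} holds for some $\delta$. Since $(a+1)^2<4N$, the matrix $M$ has a fixed point $\tau_0\in\HH$, and
$$M\tau-\tau=-\frac{3(\tau-\tau_0)(\tau-\bar\tau_0)}{3\tau+1}.$$
By Lem.~\ref{nine}, $F_N$ vanishes to order $9$ at $\delta\tau_0$.
\end{proof}

\begin{lemma}\label{fewzeros}
Let $\tau_0\in\HH$. There are at most $108\cdot2^r$ cosets $\Gamma_0(N)\delta$ such that $F_N(\delta\tau_0)=0$.
\end{lemma}

\begin{proof}
By Lem.~\ref{modular}, Lem.~\ref{nine} and \eqref{bounded}, the function $\Phi(\tau_0,\cdot)$ is a nonzero cusp form of weight $18$ for $\Gamma(3)$. The image of this group has index $12$ in $\mathrm{PSL}_2(\ZZ)$, so this form has at most $18$ zeros modulo $\Gamma(3)$. If $F_N(\delta\tau_0)=0$, then Lem.~\ref{modular}, with $\gamma_1=\gamma_2=\delta$, shows that $\delta^{-1}(N\delta\tau_0)$ is one of its zeros. Thus $E_{\tau_0}/C_\delta$ lies in a set of at most $18$ isomorphism classes.

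It remains to see that there are at most $6\cdot2^r$ isogenies of degree $N$ from $E_{\tau_0}$ to a given curve $E'$. This is clear if $\Hom(E_{\tau_0},E')$ has rank at most $1$. Otherwise the degree is a positive definite integral binary form on this group, of discriminant $D$ say. As $N$ is squarefree, an element of degree $N$ is primitive. It is therefore the first vector of an oriented basis, in which the form reads $Nx^2+bxy+cy^2$. The class of $b$ modulo $2N$ is well defined, and $b^2\equiv D\pmod{4N}$. This leaves at most $2^r$ classes, since $N$ is odd and squarefree. Two elements with the same class differ by a proper automorphism of the form, and there are at most $6$ of these.
\end{proof}

\subsection{Independence of the obstructions}

\begin{theorem}\label{independence}
Let $n$ be admissible, and let $\cS$ be a nonempty set of divisors of $n$ different from $1$. Then $\prod_{N\in\cS}F_N$ has a zero of odd order in $\HH$.
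\end{theorem}

\begin{proof}
Let $N$ be the largest element of $\cS$, and let $\tau_0$ be a zero of order $9$ of $F_N$. For $N'\in\cS$, the function $v_{N'}(\delta)=\ord_{\delta\tau_0}F_{N'}$ is defined on
$$\Gamma_0(n)\backslash\SL_2(\ZZ)=\prod_{\ell\mid n}\PP^1(\FF_\ell),$$
and it depends only on the coordinates with $\ell\mid N'$.

Let $x$ be the trivial coset, so that $v_N(x)=9$. For $\ell\mid N$, the $\ell$-th coordinate takes at most $108\cdot2^r$ values on the support of $v_N$, by Lem.~\ref{fewzeros}. As $n$ is admissible, we can choose a point $y_\ell\in\PP^1(\FF_\ell)$ which is not one of these values. Consider the box
$$\mathcal B=\prod_{\ell\mid N}\{x_\ell,y_\ell\}\times\prod_{\ell\mid n/N}\{x_\ell\}.$$
It meets the support of $v_N$ only at $x$, so the sum of $v_N$ over $\mathcal B$ is $9$. If $N'\in\cS$ is different from $N$, some prime factor of $N$ does not divide $N'$, so the sum of $v_{N'}$ over $\mathcal B$ is even. Hence $\sum_{N'\in\cS}v_{N'}$ is odd at some point of $\mathcal B$.
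\end{proof}

\section{Variation of the obstruction with the prime}\label{variation}

We first turn the forms $F_N$ into curves over $\QQ$, and bound their genus and their primes of bad reduction. We then count the points of these curves on average over $p$. The constants implied in $n^{O(1)}$ are absolute.

\subsection{Double covers of modular curves}\label{covers}

Over $U_0=\Spec\ZZ[1/6n][j,1/(j(j-1728))]$, the elliptic curve
$$\cE:\ y^2=x^3-3j(j-1728)\,x-2j(j-1728)^2$$
has invariant $j$. Let $\omega=dx/y$. The cyclic subgroups $C$ of order $n$ of $\cE$ are parametrized by a finite \'etale cover $Y_0\to U_0$ of degree $\psi(n)$, whose generic fibre is an open subset of $X_0(n)$. We regard $f_N=f_N(\cE,C[N],\omega)$ as a regular function on $Y_0$. Let $\Delta$ be the discriminant, and put
$$P_N=\Delta(\cE,\omega)^{-9\psi(N)/2}\prod_{C'}f_N(\cE,C',\omega),$$
where $C'$ runs through the cyclic subgroups of order $N$. This is a regular function on $U_0$, and $f_N$ is invertible above the locus where $P_N$ is invertible.

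\begin{lemma}\label{height}
The function $P_N$ is a nonzero element of $\ZZ[j]$. Its degree is at most $9\psi(N)/2$, and the logarithm of its Mahler measure is $O(\psi(N)\log N)$.
\end{lemma}

\begin{proof}
By \eqref{weight} and Lem.~\ref{comparison},
$$P_N(j(\tau))=\Delta(\tau)^{-9\psi(N)/2}\prod_{\Gamma_0(N)\delta}N^{18}(F_N|\delta)(\tau).$$
By \eqref{bounded}, each factor in the product is $O(N^9(\Im\tau)^{-27})$, and by Lem.~\ref{oddzero} it is not identically zero. So $P_N$ is a nonzero polynomial whose degree is bounded as stated. On the compact part of the fundamental domain where $|j|=1$, we get $\log|P_N|\le O(\psi(N)\log N)$, which bounds the Mahler measure.

For each $\delta$ we can take in \eqref{slash} a matrix $M=\left[\begin{smallmatrix}a&3b\\0&d\end{smallmatrix}\right]$ with $ad=N$, since all the divisors of $N$ are congruent to $1$ modulo $3$. Then
$$N^{18}(F_N|\delta)(\tau)=a^{18}\,\Phi(\tau,(a\tau+3b)/d).$$
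This is a series in a fractional power of $e^{2\pi i\tau}$ whose coefficients are algebraic integers. Hence the coefficients of $P_N$ are algebraic integers. They are rational because $P_N$ is a function on $U_0$.
\end{proof}

Let $P=j(j-1728)\prod_NP_N$, and let $P^\flat\in\ZZ[j]$ be the product of its distinct primitive irreducible factors. Define $B=B(n)$ as the absolute value of the product of $6n$, the leading coefficient of $P$, and the discriminant of $P^\flat$. By Lem.~\ref{height} and Mahler's inequality for the discriminant,
\begin{equation}\label{sizes}
\deg P\le n^{O(1)},\qquad \log B\le n^{O(1)}.
\end{equation}
The scheme $U=\Spec\ZZ[1/B][j,1/P]$ is the complement in $\PP^1$ of a divisor which is finite and \'etale over $\ZZ[1/B]$. Let $Y\to U$ be the restriction of $Y_0$. All the $f_N$ are units on $Y$. For a set $\cS$ of divisors $N$, put $f_\cS=\prod_{N\in\cS}f_N$, and let $Y_\cS\to Y$ be the \'etale double cover $w^2=f_\cS$.

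If a curve $V/\QQ$ has good reduction at $p$, we write $a_p(V)=p+1-\#V(\FF_p)$.

\begin{proposition}\label{charsum}
Let $\cS$ be nonempty, of even cardinality. The generic fibre of $Y_\cS$ is geometrically connected. Its smooth completion $V_\cS$ has genus at most $n^{O(1)}$ and has good reduction outside $B$. For $p\nmid B$,
$$\sum_{y\in Y(\FF_p)}\left(\frac{f_\cS(y)}p\right)=a_p(X_0(n))-a_p(V_\cS)+O(n^{O(1)}).$$
\end{proposition}

\begin{proof}
Write $(\cE_{j(\tau)},\omega)\simeq(E_\tau,c(\tau)\,2\pi i\,dz)$. Comparing Weierstrass coefficients shows that $c^2$ is a meromorphic function on $\HH$. By \eqref{weight} and Lem.~\ref{comparison}, the pull-back of $f_\cS$ to $\HH$ is
$$(c^2)^{-27\#\cS}\prod_{N\in\cS}N^{18}F_N .$$
The first factor is the square of a meromorphic function, and the product is not, by Th.~\ref{independence}. So $f_\cS$ is not a square in the function field of $X_0(n)$ over $\CC$, which is the first assertion.

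The cover $Y_\cS\to U$ is finite \'etale of degree $2\psi(n)$. It is tamely ramified along the boundary divisor, whose generic points have characteristic $0$. By Abhyankar's lemma \cite[Exp.~XIII, Prop.~5.5]{SGA1}, the normalization of $\PP^1$ in $Y_\cS$ is smooth and proper over $\ZZ[1/B]$. The same holds for $Y$. In each fibre, the genus and the number of boundary points are at most $2\psi(n)(\deg P+1)$. Finally, the character sum is equal to $\#Y_\cS(\FF_p)-\#Y(\FF_p)$.
\end{proof}

\subsection{The number of obstructed curves}

Let $\Obs(p)\subset\FF_p$ be the set of $j$-invariants of obstructed elliptic curves. The main result of this section is the following.

\begin{theorem}\label{count}
Assume $\mathrm H(\sigma)$. Then $\sum_{p\le X}\#\Obs(p)\ll_\eps X^{\sigma+\eps}$.
\end{theorem}

\begin{proof}
Let $X$ be large, and let $r$ be the least integer such that $k=2^r-1$ is at least $\log_2X$. Let $\mathcal N$ be the set of products of $r$ distinct primes $\ell\equiv1\pmod3$ with
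$$(\log X)^3<\ell\le(\log X)^{12}.$$
Since $2^r\ll\log X$, every $n\in\mathcal N$ is admissible. Moreover $n\le(\log X)^{12r}=X^{o(1)}$, and therefore $\#\mathcal N\le X^{o(1)}$.

Fix $n\in\mathcal N$. It has $k$ divisors $N\ne1$. For $p\nmid B(n)$, let $\nu_n(p)$ be the number of $y\in Y(\FF_p)$ for which the $k$ values $f_N(y)$ all have the same quadratic character. Then
$$\nu_n(p)=2^{1-k}\sum_{\#\cS\text{ even}}\ \sum_{y\in Y(\FF_p)}\left(\frac{f_\cS(y)}p\right).$$
We multiply by $e^{-p/X}\log p$ and sum over $p\nmid B(n)$. The empty set contributes $O(2^{-k}\psi(n)X^2)$, which is $O(\psi(n)X)$. For each of the other sets $\cS$, Prop.~\ref{charsum}, the bound \eqref{sizes} and Lem.~\ref{traces} give
$$\sum_{p\nmid B(n)}e^{-p/X}\log p\sum_{y\in Y(\FF_p)}\left(\frac{f_\cS(y)}p\right)\ll_\eps n^{O(1)}X^{\sigma+\eps}.$$
There are fewer than $2^{k-1}$ such sets, and $\nu_n(p)\ge0$. Hence
\begin{equation}\label{nu}
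\sum_{p\le X,\ p\nmid B(n)}\nu_n(p)\ll_\eps n^{O(1)}X^{\sigma+\eps}.
\end{equation}

Now let $p\le X$, and let $E/\FF_p$ be obstructed, with invariant $j$ and trace $t$. By Lem.~\ref{split}, there is $n\in\mathcal N$ such that $t^2-4p$ is a square modulo each prime factor of $n$. For a given $n$, at most $n^{O(1)}X$ pairs $(p,j)$ satisfy $p\mid B(n)$ or $P(j)=0$, by \eqref{sizes}. Suppose that our pair is not one of them.

For $\ell\mid n$, the polynomial $T^2-tT+p$ has a root modulo $\ell$, so the Frobenius endomorphism has an eigenvector in $E[\ell]$. Thus $E$ has a cyclic subgroup $C$ of order $n$ defined over $\FF_p$. As $j\ne0,1728$, an isomorphism $E\simeq\cE_j$ over $\overline{\FF}_p$ is unique up to sign. It therefore carries $C$ to a rational subgroup of $\cE_j$, that is, to a point $y\in Y(\FF_p)$ above $j$. Let $\omega_E$ be a nonzero invariant differential of $E$ over $\FF_p$. By \eqref{weight}, the values $f_N(E,C[N],\omega_E)$ differ from the $f_N(y)$ by a nonzero factor independent of $N$. They are therefore nonzero, and by Lem.~\ref{nonsquare} they are all non-squares. So the ratios $f_N(y)/f_{N'}(y)$ are squares, and $y$ is counted by $\nu_n(p)$.

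Summing \eqref{nu} over $n\in\mathcal N$ gives the result.
\end{proof}

\subsection{From curves to primes}

\begin{proof}[Proof of Th.~\ref{main}]
Let $R=X^{(2\sigma-1)/3}$. Suppose that $5\le p\le X$ and that $E/\FF_p$ is obstructed, with trace $t$. Put $D=t^2-4p<0$. The pair $(t,D)$ determines $p$, so $O(R\sqrt X)$ primes arise with $|D|\le R$.

Suppose that $|D|>R$. All the elliptic curves of trace $t$ over $\FF_p$ are isogenous to $E$, so they are all obstructed. By Deuring's theorem \cite[Th.~4.6]{schoof}, their number up to isomorphism is the Kronecker class number of $D$. By Siegel's theorem this is $\gg_\eps|D|^{1/2-\eps}$. At most $6$ of these curves share a $j$-invariant, so $\#\Obs(p)\gg_\eps R^{1/2-\eps}$. By Th.~\ref{count}, this happens for $O_\eps(X^{\sigma+2\eps}R^{-1/2})$ primes. The theorem follows, since
$$R\sqrt X=X^\sigma R^{-1/2}=X^{(4\sigma+1)/6}.\qedhere$$
\end{proof}

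\begin{remark*}
The first part of the hypothesis has been used only for the curves $X_0(n)$ and $V_\cS$. In Lem.~\ref{traces}, Weil's bound alone gives the exponent $3/2$ in place of $\sigma$. Any exponent below $5/4$ in that lemma, for these curves, would be enough for Cor.~\ref{optimal}, together with Lem.~\ref{split}.
\end{remark*}

\appendix
\section{}

\subsection{Two sums over primes}

Both estimates are standard consequences of a zero-free half-plane. We include the proofs because their uniformity matters.

\begin{lemma}\label{traces}
Assume $\mathrm H(\sigma)$. Let $V/\QQ$ be a curve of genus $g$, with good reduction outside an integer $B\ge2$. For $X\ge2$,
$$\sum_{p\nmid B}a_p(V)\,e^{-p/X}\log p\ll_\eps g^2X^{\sigma+\eps}\log B,$$
where the implied constant does not depend on $V$ or $B$.
\end{lemma}

\begin{proof}
We may assume $g\ge1$ and $\eps<1/4$. The conductor $\mathfrak f$ is supported on the primes dividing $B$, and its exponents are $O(g^2)$ by \cite{BK}. So $\log\mathfrak f\ll g^2\log B$. Write
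$$-\frac{L'}{L}(V,s)=\sum_{h\ge1}b(h)h^{-s}.$$
The coefficients are supported on prime powers, $|b(p^i)|\le2g\,p^{i/2}\log p$, and $b(p)=a_p(V)\log p$ for $p\nmid B$.

Let $1\le\Re s\le2$, and put $\mathcal L=\log\mathfrak f+g\log(|\Im s|+3)$. By \cite[Prop.~5.7]{IK}, there are $O(\mathcal L)$ zeros $\rho$ with $|s-\rho|<1$, and
$$\frac{L'}L(V,s)=\sum_{|s-\rho|<1}\frac1{s-\rho}+O(\mathcal L),$$
with absolute constants. By the hypothesis, this is $O(\mathcal L/\eps)$ for $\Re s\ge\sigma+\eps$. In the formula
$$\sum_hb(h)e^{-h/X}=-\frac1{2\pi i}\int_{\Re s=2}\frac{L'}L(V,s)\,\Gamma(s)X^s\,ds,$$
we move the line of integration to $\Re s=\sigma+\eps$, and obtain the bound of the statement. The higher prime powers contribute $O_\eps(gX^{1+\eps})$ to the left-hand side, and the primes dividing $B$ contribute $O(g\sqrt X\log B)$.
\end{proof}

\begin{lemma}\label{split}
Assume $\mathrm H(\sigma)$. If $X$ is large enough and $-4X\le D<0$, there are at least $\log X$ primes $\ell\equiv1\pmod3$ with $(\log X)^3<\ell\le(\log X)^{12}$ such that $D$ is a square, possibly zero, modulo $\ell$.
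\end{lemma}

\begin{proof}
Let $\xi_1,\xi_2,\xi_3$ be the primitive characters attached to $\QQ(\sqrt{-3})$, $\QQ(\sqrt D)$ and $\QQ(\sqrt{-3D})$. The last one may be trivial. Let $z=(\log X)^6$. For a nontrivial $\xi_i$, the argument of Lem.~\ref{traces} on the line $\Re s=4/5$ gives
$$\sum_\ell\xi_i(\ell)\,e^{-\ell/z}\log\ell\ll z^{4/5}\log X=z^{29/30}.$$
By the prime number theorem it follows that, uniformly in $D$,
$$\sum_\ell\bigl(1+\xi_1(\ell)+\xi_2(\ell)+\xi_3(\ell)\bigr)e^{-\ell/z}\log\ell\ge(1+o(1))\,z .$$
The primes $\ell\le\sqrt z$ and $\ell>z^2$ contribute $o(z)$. For the remaining ones, the factor in parentheses equals $(1+\xi_1(\ell))(1+\xi_2(\ell))$. It is at most $4$, and it vanishes unless $\ell\equiv1\pmod3$ and $D$ is a square modulo $\ell$. So there are $\gg z/\log z$ primes as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} A. Brumer, K. Kramer, The conductor of an abelian variety, Compositio Math. \textbf{92} (1994), 227--248.

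\bibitem{cochrane} A. Cochrane, Breaking the square-root barrier for Paley cliques and bilinear character sums, arXiv:2612.36673 (2026).

\bibitem{SGA1} A. Grothendieck, \textit{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. \textbf{224}, Springer, 1971.

\bibitem{HLP} E. Howe, F. Lepr\'evost, B. Poonen, Large torsion subgroups of split Jacobians of curves of genus two or three, Forum Math. \textbf{12} (2000), 315--364.

\bibitem{ibukiyama} T. Ibukiyama, On rational points of curves of genus 3 over finite fields, Tohoku Math. J. \textbf{45} (1993), 311--329.

\bibitem{ichikawa} T. Ichikawa, Theta constants and Teichm\"uller modular forms, J. Number Theory \textbf{61} (1996), 409--419.

\bibitem{igusa} J.-I. Igusa, Modular forms and projective invariants, Amer. J. Math. \textbf{89} (1967), 817--855.

\bibitem{IK} H. Iwaniec, E. Kowalski, \textit{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. \textbf{53}, 2004.

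\bibitem{LR} G. Lachaud, C. Ritzenthaler, On a conjecture of Serre on abelian threefolds, arXiv preprint (2007).

\bibitem{LRZ} G. Lachaud, C. Ritzenthaler, A. Zykin, Jacobians among abelian threefolds: a formula of Klein and a question of Serre, Math. Res. Lett. \textbf{17} (2010), 323--333.

\bibitem{lauter} K. Lauter, The maximum or minimum number of rational points on genus three curves over finite fields, with an appendix by J.-P. Serre, Compositio Math. \textbf{134} (2002), 87--111.

\bibitem{mestre} J.-F. Mestre, Courbes de genre 3 avec $S_3$ comme groupe d'automorphismes, arXiv preprint (2010).

\bibitem{milne} J.S. Milne, Abelian varieties, in \textit{Arithmetic geometry} (Storrs, 1984), 103--150, Springer, 1986.

\bibitem{NR} E. Nart, C. Ritzenthaler, Genus 3 curves with many involutions and application to maximal curves in characteristic 2, Contemp. Math. \textbf{521} (2010), 71--85.

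\bibitem{explicit} C. Ritzenthaler, Explicit computations of Serre's obstruction for genus-3 curves and application to optimal curves, LMS J. Comput. Math. \textbf{13} (2010), 192--207.

\bibitem{survey} C. Ritzenthaler, Optimal curves of genus 1, 2 and 3, arXiv:1101.5871 (2011).

\bibitem{RS} M. Rosen, J.H. Silverman, On the rank of an elliptic surface, Invent. Math. \textbf{133} (1998), 43--67.

\bibitem{schoof} R. Schoof, Nonsingular plane cubic curves over finite fields, J. Combin. Theory Ser. A \textbf{46} (1987), 183--211.

\bibitem{serre} J.-P. Serre, \textit{Rational points on curves over finite fields}, Documents Math\'ematiques \textbf{18}, Soc. Math. France, 2020.

\end{thebibliography}

\end{document}
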